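\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\let\phi=\varphi
\let\epsilon=\varepsilon

\title{On nodal domains in symmetric spaces and convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Courant's bound $n$ for the number of nodal domains of the $n$th eigenfunction
was improved by Pleijel and by B\'erard and Meyer, in the limit $n\to\infty$ on a
fixed space. For balls and spheres of any dimension, Helffer and Persson
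Sundqvist decided for every $n$ whether it is attained, using the explicit form
of the eigenfunctions.

We prove a weighted form of Courant's theorem, valid at every eigenvalue of every
compact manifold with non-negative Ricci curvature. On a class of manifolds
containing all compact symmetric spaces with their Killing metric, it gives the
bound $Cn^{1-c}+Ce^{-cd}n$, with constants independent of the dimension $d$. It
follows that on all but finitely many irreducible symmetric spaces of compact
type, and for the Dirichlet problem in all but finitely many cubes, only the first
two eigenvalues are Courant sharp. We also prove an explicit Pleijel theorem for
the Neumann problem in an arbitrary convex body. Its Courant sharp eigenvalues are
at most a universal constant times the square of the ratio of surface area to
volume.
\end{abstract}

\maketitle

\section{Introduction and main results}
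We study the number $\mu(u)$ of nodal domains of an eigenfunction $u$ of the
Laplacian, that is, the number of connected components of $\{u\neq0\}$. Our
interest is in bounds where both the eigenvalue and the dimension $d$ are
arbitrary.

Let $\lambda_1<\lambda_2\leq\cdots$ be the eigenvalues, repeated according to
multiplicity, and let $N(\lambda)$ be the number of those strictly below
$\lambda$. The \emph{label} of an eigenvalue $\lambda$ is $n=N(\lambda)+1$.
Courant's theorem states that $\mu(u)\leq n$, and the eigenvalue is \emph{Courant
sharp} if equality holds for some $u$. This is always the case for $\lambda_1$ and
$\lambda_2$. By the theorem of Pleijel~\cite{Pl}, extended in~\cite{BeMe}, one has
$\limsup\mu/n\leq\gamma(d)<1$ on a closed manifold or with Dirichlet condition,
for $d\geq2$. This limit says nothing about a given eigenvalue. The Courant sharp
eigenvalues have been listed for a number of spaces in dimension two and three,
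among them $\mathbb S^2$~\cite{Ley} and the three-dimensional cube~\cite{HK}, and
for balls and spheres in all dimensions by Helffer and Persson
Sundqvist~\cite{HPS}. We show that their answer for balls and spheres is the rule
in high dimension.

\begin{thm}\label{thm:sharp}
There is a number $d_0$ such that, for $d\geq d_0$, no eigenvalue beyond
$\lambda_2$ is Courant sharp for
\begin{enumerate}
\item[(a)] any irreducible symmetric space of compact type of dimension $d$, and
more generally any compact strongly isotropy irreducible space of dimension $d$;
\item[(b)] the Dirichlet Laplacian in the cube $(0,\pi)^d$.
\end{enumerate}
In these cases $\mu(u)\leq Cd^{-c}n$ for every eigenvalue beyond $\lambda_2$, with
universal constants $C,c>0$.
\end{thm}

Here \emph{strongly isotropy irreducible} means $M=G/H$ with an invariant metric,
where $G$ is compact and connected and the identity component of $H$ acts
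irreducibly on the tangent space~\cite{Wo}. Theorem~\ref{thm:sharp} comes from an
improvement of Courant's bound by a power, for which no symmetry is needed. Recall
that the mean curvature vector of an isometric immersion $F$ into a Euclidean space
is $\Delta F$.

\begin{thm}\label{thm:power}
Let $M$ be a closed connected manifold of dimension $d$ with $\Ric\geq K>0$. Assume
that it has an isometric immersion $F$ into a Euclidean space with
$|\Delta F|^2\leq AdK$, where $A\geq1$. Then every eigenfunction with label $n$
satisfies
\[
\mu(u)\leq\max\bigl\{(3n)^{1/(1+\epsilon)},\ 3e^{-d/750}\,n\bigr\},
\qquad \epsilon=\frac1{256A^3}\,.
\]
\end{thm}

The assumption holds with $A=16$ for every symmetric space of compact type with
its Killing metric, irreducible or not. It holds with $A=2a^2$ for every closed
convex hypersurface with principal curvatures in $[1,a]$. Behind
Theorem~\ref{thm:power} is the following intrinsic inequality.

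\begin{thm}\label{thm:heat}
Let $M$ be a compact connected manifold of dimension $d$ with $\Ric\geq K\geq0$.
If $M$ has a boundary, assume that it is smooth and convex and impose the Neumann
condition. Every eigenfunction with eigenvalue $\lambda>0$ satisfies
\begin{equation}\label{eq:heat}
\mu(u)\,\bigl(e^{G}-1\bigr)\leq\sum_{\lambda_j<\lambda}
\bigl(e^{\tau(\lambda-\lambda_j)}-1\bigr)
\end{equation}
for each of the following pairs $(\tau,G)$:
\begin{align}
&\tau=\frac{d}{2\lambda}\,\frac{r}{1-r^2}\,,\quad
G=\tau\lambda-\frac d2\,(2\artanh r-r)\geq\frac{dr^3}{6}\,,
&&0<r<1,\label{eq:pair1}\\
&\tau>0,\quad G=\tau\lambda-\frac{2\lambda}{K}\tanh\frac{K\tau}{2}\,,
&&\text{if }K>0.\label{eq:pair2}
\end{align}
\end{thm}

Our last result concerns the Neumann problem in $\mathbb R^d$. Pleijel's theorem
was obtained in~\cite{Pol} for piecewise analytic plane domains, in~\cite{HPS} for
balls (with the constant $\gamma(d-1)$), in~\cite{Le} for $C^{1,1}$ domains and
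in~\cite{DFV} for Lipschitz domains. Geometric bounds for the Courant sharp
eigenvalues of convex domains, with constants depending on $d$, are given
in~\cite{GL,GHLS}. In the next statement nothing is assumed about the boundary and
the dependence on $d$ is explicit.

\begin{thm}\label{thm:convex}
Let $\Omega\subset\mathbb R^d$, $d\geq2$, be bounded, open and convex, and put
$\sigma=|\partial\Omega|/|\Omega|$. Every Neumann eigenfunction with eigenvalue
$\lambda\geq16\sigma^2$ and label $n$ satisfies
\[
\mu(u)\leq\gamma(d)\,\exp\bigl(5d\eta+11\sqrt{d\eta}\,\bigr)\,n,
\qquad\eta=(\sigma^2/\lambda)^{1/4}.
\]
In particular, there is a constant $C$, independent of $\Omega$ and of $d$, such
that all Courant sharp Neumann eigenvalues are at most $C\sigma^2$.
\end{thm}

One reason to ask these questions is the theory of spectral minimal partitions.
Let $\mathfrak L_k$ be the infimum of $\max_i\lambda_1(D_i)$ over $k$ disjoint open
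sets, where $\lambda_1(D_i)$ is the Dirichlet ground state energy. Then
$\mathfrak L_k\geq\lambda_k$, and in the plane equality characterizes the Courant
sharp eigenvalues~\cite{HHOT}; see~\cite{BH} for a survey. The two-dimensional
theory has advanced recently, with the minimal $3$-partition of the disc~\cite{Su}
and the hexagonal asymptotics of $\mathfrak L_k$~\cite{Zh}, but these results have
no counterpart on general spaces of high dimension. Our proofs apply to arbitrary
partitions, see Remark~\ref{rem:partitions}.

Section~\ref{sec:spectrum} contains what we need about the spectrum. From the
known inequalities of Yang type we deduce that $N(\lambda)$ grows at a definite
exponential rate, and we check the assumption of Theorem~\ref{thm:power} for
symmetric spaces.

In Section~\ref{sec:Courant} we prove Theorems~\ref{thm:heat}, \ref{thm:power}
and~\ref{thm:sharp}. The idea is that a \emph{non-negative} function of energy
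$\lambda$ must have a part of its spectral mass well below $\lambda$. We measure
this by comparing the heat flow of the function with a slowed down heat flow of
its square. The eigenfunction has $\mu(u)$ such pieces, they are orthogonal, and
there are few eigenvalues well below $\lambda$. Neither the Faber--Krahn inequality
nor the Weyl law is used.

In Section~\ref{sec:Pleijel} we turn to Pleijel's theorem and prove
Theorem~\ref{thm:convex}. The heat flow is used there to replace the Neumann
problem by a Dirichlet problem in a slightly larger domain.

\begin{remark}
The proof gives $d_0=3^{2^{20}}$, which we have not tried to reduce. For the
irreducible symmetric spaces of compact type and the cubes with $2\leq d<d_0$,
which are finitely many up to scaling, we only know from~\cite{BeMe} that the
Courant sharp eigenvalues are finitely many. We do not determine them. It would be
interesting to know if Theorem~\ref{thm:sharp} holds with $d_0=3$.
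\end{remark}

\section{Spectrum of the Laplace operator on a submanifold of $\mathbb R^m$}
\label{sec:spectrum}

The first statement is the inequality of Yang and of Harrell and Stubbe~\cite{HS},
in the form given for submanifolds in~\cite{EHI}. We include its short proof.

\begin{prop}\label{prop:Yang}
Let $F\colon M\to\mathbb R^m$ be an isometric immersion of a closed manifold of
dimension $d$, with $|\Delta F|^2\leq4b$. Then, for all $z\in\mathbb R$,
\begin{equation}\label{eq:Yang}
d\sum_j(z-\lambda_j)_+^2\leq4\sum_j(z-\lambda_j)_+(\lambda_j+b).
\end{equation}
The same holds with $b=0$ for the Dirichlet eigenvalues of a bounded domain in
$\mathbb R^d$.
\end{prop}

\begin{proof}
For a domain, take $F(x)=x$. Let $(\phi_j)$ be a real orthonormal basis of
eigenfunctions and put $w_{ij}=\sum_a\langle F_a\phi_i,\phi_j\rangle^2=w_{ji}$. We
have
\[
(-\Delta-\lambda_i)(F\phi_i)=-2\,dF(\nabla\phi_i)-\phi_i\Delta F.
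\]
The first vector on the right is tangent and the second is normal. Since
$|dF|^2=d$, pairing with $F\phi_i$ and taking the squared norm give
\[
\sum_j(\lambda_j-\lambda_i)w_{ij}=d,\qquad
\sum_j(\lambda_j-\lambda_i)^2w_{ij}\leq4(\lambda_i+b).
\]
Hence, for $\lambda_i<z$,
\[
d(z-\lambda_i)^2-4(z-\lambda_i)(\lambda_i+b)
\leq\sum_j(z-\lambda_i)(z-\lambda_j)(\lambda_j-\lambda_i)w_{ij}\,.
\]
We sum over these $i$. The terms with $\lambda_j<z$ cancel by antisymmetry, and
the others are non-positive.
\end{proof}

We next bound the right-hand side of~\eqref{eq:heat}. The differential inequality
for Riesz means used in the proof is due to Harrell and Hermi~\cite{HH}.

\begin{lemma}\label{lem:growth}
Let $0\leq\lambda_j\to\infty$ be a sequence satisfying~\eqref{eq:Yang}, with $b>0$.
If $\lambda>0$ and $0<\tau\leq d/(4(\lambda+b))$, then
\[
\sum_{\lambda_j<\lambda}\bigl(e^{\tau(\lambda-\lambda_j)}-1\bigr)\leq2N(\lambda).
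\]
\end{lemma}

\begin{proof}
Put $R_p(z)=\sum_j(z-\lambda_j)_+^p$, $N=N(\lambda)$ and
$\beta=(d+4)/(2(\lambda+b))$. Inequality~\eqref{eq:Yang} reads
$(d+4)R_2(z)\leq4(z+b)R_1(z)$. Thus $R_2'=2R_1\geq\beta R_2$ for $z\leq\lambda$,
and
\[
R_2(\lambda-x)\leq e^{-\beta x}R_2(\lambda),\qquad x\geq0.
\]
By the Cauchy--Schwarz inequality,
$\beta R_2(\lambda)\leq2R_1(\lambda)\leq2\sqrt{NR_2(\lambda)}$. Therefore
$R_2(\lambda)\leq4N/\beta^2$ and $R_1(\lambda)\leq2N/\beta$. By Taylor's formula,
the sum to be estimated equals
\[
\tau R_1(\lambda)+\frac{\tau^2}2R_2(\lambda)
+\frac{\tau^3}2\int_0^\infty e^{\tau x}R_2(\lambda-x)\,dx.
\]
With $\omega=\tau/\beta\leq1/2$, this is at most
\[
2N\Bigl(\omega+\omega^2+\frac{\omega^3}{1-\omega}\Bigr)
=\frac{2N\omega}{1-\omega}\leq2N.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:symmetric}
Let $M$ be a symmetric space of compact type, or a compact strongly isotropy
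irreducible space with $d\geq2$. Give it the metric induced by minus the Killing
form. Then $\Ric\geq1/4$, and $M$ has an isometric immersion into a Euclidean space
with $|\Delta F|^2\leq4d$. In the isotropy irreducible case, $\lambda_2$ has
multiplicity at least $d+1$.
\end{lemma}

In the isotropy irreducible case every invariant metric is a multiple of this one,
by Schur's lemma.

\begin{proof}
Write $M=\mathsf G/\mathsf H$, with $\mathsf G$ compact, connected and acting
effectively. It is semisimple. In the isotropy irreducible case this is because
a central Killing field would give a tangent vector fixed by $\mathsf H$. Let
$\mathfrak g=\mathfrak h\oplus\mathfrak p$ be the orthogonal decomposition, and let
$(X_a)$ be an orthonormal basis of $\mathfrak g$ adapted to it. Then
$-\sum_a(\ad X_a)^2$ is the identity of $\mathfrak g$. The Ricci endomorphism is
\[
\tfrac14-\tfrac12\sum_{X_a\in\mathfrak h}(\ad X_a)^2|_{\mathfrak p}\geq\tfrac14\,,
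\]
see~\cite{WZ}.

The group acts orthogonally on $\operatorname{End}(\mathfrak g)$, with the
Hilbert--Schmidt norm, by $\pi(g)B=\Ad(g)B\Ad(g)^{-1}$. Its Casimir operator
$\mathcal C=-\sum_a d\pi(X_a)^2$ satisfies $0\leq\mathcal C\leq4$, because
\[
\sum_a\|[\ad X_a,B]\|^2
\leq2\sum_a\bigl(\|(\ad X_a)B\|^2+\|B(\ad X_a)\|^2\bigr)=4\|B\|^2.
\]
Let $B_0$ be the orthogonal projection onto $\mathfrak p$ and put
$\Phi(g\mathsf H)=\pi(g)B_0$. The Laplacian of $M$ is $\sum_aX_a^2$, acting on
functions on $\mathsf G$ that are right invariant under $\mathsf H$. Hence, at
every point,
\[
|d\Phi|^2=\langle\mathcal CB_0,B_0\rangle,\qquad
|\Delta\Phi|^2=\|\mathcal CB_0\|^2\leq4|d\Phi|^2.
\]
It remains to see that a multiple of $\Phi$ is isometric. If $M$ is symmetric and
$X\in\mathfrak p$, then $\ad X$ exchanges $\mathfrak p$ and $\mathfrak h$, so
$\|[\ad X,B_0]\|^2=\|\ad X\|^2=|X|^2$. If $M$ is isotropy irreducible, then $\Phi$
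is not constant, since $\mathfrak h$ is not an ideal. The form induced by $\Phi$ is
invariant, hence a positive multiple of the metric.

The last argument, due to Takahashi~\cite{Ta}, also shows that an orthonormal basis
of the eigenspace of $\lambda_2$ defines an immersion of $M$. A closed manifold of
dimension $d$ has no immersion into $\mathbb R^m$ for $m\leq d$.
\end{proof}

\section{Courant sharpness}\label{sec:Courant}

\subsection{The heat flow of a non-negative function}
In this subsection $M$ is as in Theorem~\ref{thm:heat}, and $P_t=e^{t\Delta}$. If
$\|u\|=1$ and $\|\nabla u\|^2\leq\lambda$, then
$\langle u,P_\tau u\rangle\geq e^{-\tau\lambda}$ by Jensen's inequality, with
equality for an eigenfunction with eigenvalue $\lambda$. For a function of one sign
there is a gain.

\begin{lemma}\label{lem:positive}
Let $u\in H^1(M)$ satisfy $u\geq0$, $\|u\|=1$ and $\|\nabla u\|^2\leq\lambda$. For
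each pair $(\tau,G)$ in~\eqref{eq:pair1} or~\eqref{eq:pair2},
\[
\langle u,P_\tau u\rangle\geq e^{G-\tau\lambda}.
\]
\end{lemma}

Step~1 below is the decay of the Fisher information, from~\cite{BE,Vi}. Step~2 is
the easy half of the dynamical formula for the Schr\"odinger problem~\cite{GLR}.
Related estimates for the entropic cost under curvature conditions are found
in~\cite{CCG}.

\begin{proof}
The Rayleigh quotient of $P_su$ does not increase with $s$, and $P_su\to u$ in
$L^2$ as $s\to0$. We may therefore assume that $u$ is smooth, strictly positive and
satisfies the boundary condition.

\emph{Step 1.} Put
\[
\rho_\theta=P_\theta(u^2),\qquad f=\log\rho_\theta,\qquad
I(\theta)=\int_M\rho_\theta|\nabla f|^2.
\]
Then $\int\rho_\theta=1$, the function $I$ is continuous on $[0,\infty)$, and
$I(0)\leq4\lambda$. For $\theta>0$ we use $\partial_\theta f=\Delta f+|\nabla f|^2$,
integration by parts and Bochner's formula to obtain
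\[
I'=-2\int_M\rho_\theta\bigl(|\Hess f|^2+\Ric(\nabla f,\nabla f)\bigr)
-2\int_{\partial M}\rho_\theta\,\mathrm{II}(\nabla f,\nabla f),
\]
where $\mathrm{II}\geq0$ is the second fundamental form. Now
$|\Hess f|^2\geq(\Delta f)^2/d$ and $\int\rho_\theta\Delta f=-I$. Thus
$I'\leq-2I^2/d-2KI$, which gives the two bounds
\begin{equation}\label{eq:Fisher}
I(\theta)\leq\frac{4\lambda}{1+8\lambda\theta/d}\,,\qquad
I(\theta)\leq4\lambda e^{-2K\theta}.
\end{equation}

\emph{Step 2.} Let $t=\tau/2$, and let $\theta\in C^1([0,t])$ be strictly
increasing with $\theta(0)=0$. We claim that
\begin{equation}\label{eq:action}
-\log\langle u,P_\tau u\rangle
\leq\frac12\int_0^t\bigl(1+\theta'(s)^2\bigr)\,I(\theta(s))\,ds.
\end{equation}
Write $v=P_su$, $\rho=\rho_{\theta(s)}$ and
\[
E(s)=\int_M\rho\log\frac{v^2}{\rho}\,.
\]
Then $E(0)=0$, and by Jensen's inequality
$E(t)\leq\log\|P_tu\|^2=\log\langle u,P_\tau u\rangle$. With $p=\nabla\log v$ and
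$q=\nabla\log\rho$, we find for $s>0$
\begin{align*}
E'&=\theta'\int_M\Delta\rho\,\log\frac{v^2}{\rho}+2\int_M\frac\rho v\,\Delta v\\
&=\int_M\rho\,\bigl(2|p|^2-2(1+\theta')\,p\cdot q+\theta'|q|^2\bigr)\\
&=2\int_M\rho\,\Bigl|p-\frac{1+\theta'}2\,q\Bigr|^2-\frac{1+\theta'^2}{2}\,I(\theta).
\end{align*}
There are no boundary terms, since $v$ and $\rho$ satisfy the Neumann condition.
Dropping the square and integrating proves~\eqref{eq:action}.

\emph{Step 3, the pair~\eqref{eq:pair1}.} We put $y^2=1+8\lambda\theta/d$ and
$s=dx/(4\lambda)$, so that $x$ runs from $0$ to $x_0=r/(1-r^2)$. By the first bound
in~\eqref{eq:Fisher}, the right-hand side of~\eqref{eq:action} is at most
\[
\frac d2\int_0^{x_0}\bigl(y^{-2}+y_x^2\bigr)\,dx.
\]
We choose $y^2=(1-r^2)^{-1}-(1-r^2)(x_0-x)^2$. This function is increasing, with
$y(0)=1$, and
\[
y_x^2=y^{-2}-(1-r^2),\qquad\int_0^{x_0}y^{-2}\,dx=\artanh r.
\]
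The bound becomes $\frac d2(2\artanh r-r)=\tau\lambda-G$. Expanding in powers of
$r$, we also see that
\[
G=\frac d2\sum_{j\geq1}\frac{2j-1}{2j+1}\,r^{2j+1}\geq\frac{dr^3}6\,.
\]

\emph{Step 4, the pair~\eqref{eq:pair2}.} We choose $\theta$ so that
$y=e^{-K\theta}$ equals $\cosh(K(t-s))/\cosh(Kt)$. By the second bound
in~\eqref{eq:Fisher}, the right-hand side of~\eqref{eq:action} is at most
\[
2\lambda\int_0^t\bigl(y^2+K^{-2}y'^2\bigr)\,ds=\frac{2\lambda}K\tanh(Kt)
=\tau\lambda-G.\qedhere
\]
\end{proof}

\subsection{Courant's theorem with curvature}
In view of the cube, we prove Theorem~\ref{thm:heat} for a part of the spectrum.

\begin{prop}\label{prop:trace}
Let $\mathcal H\subset L^2(M)$ be a closed subspace spanned by eigenfunctions and
containing the constants, and let $(\lambda_j)$ be the eigenvalues of $-\Delta$ in
$\mathcal H$. Let $u_1,\dots,u_k\in\mathcal H\cap H^1(M)$ be non-negative and
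orthonormal, with $\|\nabla u_i\|^2\leq\lambda$. Then~\eqref{eq:heat} holds with $k$
in place of $\mu(u)$. If $K>0$, then moreover
\begin{equation}\label{eq:low}
k\leq e^{2\lambda/K}.
\end{equation}
\end{prop}

\begin{proof}
Let $B$ be the positive part of the operator $e^{\tau\lambda}P_\tau-1$ on
$\mathcal H$. Its trace is the right-hand side of~\eqref{eq:heat}. By
Lemma~\ref{lem:positive}, $\langle u_i,Bu_i\rangle\geq e^G-1$. Since $B\geq0$ and
the $u_i$ are orthonormal, the sum of these $k$ numbers is at most the trace.

To get~\eqref{eq:low}, use the pair~\eqref{eq:pair2}, multiply by
$e^{-\tau\lambda}$ and let $\tau\to\infty$. The left-hand side tends to
$ke^{-2\lambda/K}$ and the right-hand side to $1$.
\end{proof}

The bound~\eqref{eq:low} also follows from the logarithmic Sobolev inequality
of~\cite{BE}.

\begin{proof}[Proof of Theorem~\ref{thm:heat}]
For each nodal domain $D$, the function $|u|\mathbf 1_D$ belongs to $H^1(M)$.
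Testing the equation with it shows that its Rayleigh quotient is $\lambda$. We
normalize these functions and apply Proposition~\ref{prop:trace} with
$\mathcal H=L^2(M)$.
\end{proof}

\begin{remark}
The exponential rate in $d$ is the same as in Pleijel's theorem. Summing
Lemma~\ref{lem:positive} over the nodal domains gives
$\mu(u)\leq e^{\tau\lambda-G}\sum_je^{-\tau\lambda_j}$. If we use~\eqref{eq:pair1}
and the Weyl law, and let first $\lambda\to\infty$ and then $r\to1$, we get
\[
\limsup\frac{\mu}{n}\leq\Gamma\Bigl(\frac d2+1\Bigr)\Bigl(\frac8{ed}\Bigr)^{d/2}
\sim\sqrt{\pi d}\,\Bigl(\frac2e\Bigr)^d .
\]
This should be compared with $\gamma(d+1)/\gamma(d)\to2/e$, see~\cite{HPS}.
\end{remark}

\begin{remark}
Theorem~\ref{thm:heat} gives a criterion in terms of the spectrum alone. Assume that
$N(\lambda-x)\leq Be^{-mx/(2\lambda)}N(\lambda)$ for all $x>0$, where $0<m\leq d$.
Take $\tau=m/(4\lambda)$ in~\eqref{eq:pair1}, so that $r\geq3m/(8d)$. The right-hand
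side of~\eqref{eq:heat} equals $\int_0^\infty\tau e^{\tau x}N(\lambda-x)\,dx$, which
is at most $BN(\lambda)$. Together with $\mu(u)\leq n$, this yields
\[
\mu(u)\leq(1+B)\,n\exp\Bigl(-\frac{m^3}{114\,d^2}\Bigr).
\]
Thus $\lambda$ is not Courant sharp if the spectrum below it grows as in dimension
$m\gg d^{2/3}$.
\end{remark}

\subsection{The gain of a power}\label{sec:power}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
We may assume that the eigenvalue $\lambda$ is positive. Put $k=\mu(u)$ and
$b=AdK/4$. By Proposition~\ref{prop:Yang}, Lemma~\ref{lem:growth} and
Theorem~\ref{thm:heat},
\begin{equation}\label{eq:combined}
k\,(e^G-1)\leq2N(\lambda)\quad\text{whenever}\quad\tau\leq\frac d{4(\lambda+b)}\,.
\end{equation}
Since $k\leq n$, it follows that $ke^G\leq3n$. We choose $\tau$ according to the
size of $\lambda$.

\emph{Case 1, $\lambda\geq b$}:

We use~\eqref{eq:pair1} with $r=1/5$. Then $\tau=5d/(48\lambda)\leq d/(8\lambda)$ is
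allowed in~\eqref{eq:combined}, and $G\geq d/750$. Hence $k\leq3e^{-d/750}n$.

\emph{Case 2, $\lambda\leq b$}:

We use~\eqref{eq:pair2} with $\tau=d/(8b)=1/(2AK)$, which is allowed
in~\eqref{eq:combined}. Put $x=K\tau/2=1/(4A)$. Since $x\leq1/4$, we have
$x-\tanh x\geq x^3/4=\epsilon$. By~\eqref{eq:low},
\[
G=\frac{2\lambda}K\,(x-\tanh x)\geq\epsilon\,\frac{2\lambda}K\geq\epsilon\log k.
\]
Hence $k^{1+\epsilon}\leq3n$.
\end{proof}

\begin{remark}\label{rem:partitions}
The proof of~\eqref{eq:combined} and both lower bounds for $G$ apply to any $k$
disjoint open sets with ground state energies below $\lambda$. Letting $\lambda$
decrease to $\mathfrak L_k$, we find, under the assumptions of
Theorem~\ref{thm:power},
\[
\mathfrak L_k\geq\lambda_j\quad\text{for all}\quad
j\leq\frac k2\bigl(\min\{k^\epsilon,e^{d/750}\}-1\bigr).
\]
\end{remark}

\begin{remark}
Apart from the constants, the form of the bound is optimal. Take
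$M=(\mathbb S^2)^m$, so that $d=2m$, and bound the label by
$n\leq e^{t\lambda}\sum_je^{-t\lambda_j}$. A product of $m$ spherical harmonics of
degree $\ell$, each with at least $\ell^2/2$ nodal domains, has
$n\leq(C\ell^2)^m$, as is seen with $t=\ell^{-2}$. So $\mu\geq C^{-d}n$ for
arbitrarily large $n$. A product of $j=\delta m$ linear functions on different
factors has $\mu=2^j$ and $n\leq(C/\delta)^j$, as is seen with $e^{-2t}=\delta$. For
small $\delta$ this lies in the range where the first term dominates, and $\mu$ is
at least a power of $n$ depending only on $\delta$.

The assumption $K>0$ cannot be replaced by $\Ric\geq0$ and homogeneity. The product
of a circle with a small sphere has as many Courant sharp eigenvalues as one likes.
\end{remark}

\subsection{Symmetric spaces}
Let $M$ be as in Theorem~\ref{thm:sharp}(a). By Lemma~\ref{lem:symmetric}, after a
change of scale, Theorem~\ref{thm:power} applies with $K=1/4$, $A=16$ and
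$\epsilon=2^{-20}$. By the same lemma, every eigenvalue beyond $\lambda_2$ has label
$n\geq d+2$. Therefore
\[
\frac{\mu(u)}n\leq
\max\Bigl\{\Bigl(\frac{3}{(d+2)^{\epsilon}}\Bigr)^{1/(1+\epsilon)},\ 3e^{-d/750}\Bigr\}.
\]
The right-hand side is at most $Cd^{-c}$, and it is less than $1$ if
$d\geq3^{2^{20}}$. This proves Theorem~\ref{thm:sharp}(a).

\subsection{The cube}
Let $Q=(0,\pi)^d$, with Dirichlet eigenvalues $\lambda_j$, and put
$\tilde\lambda_j=\lambda_j-d$. We realize these numbers as a part of the spectrum of
$M=(\mathbb S^3)^d$, which has dimension $3d$ and $\Ric=2$. Let
$X\colon M\to\overline Q$ be given by the polar angles in the $d$ factors. It maps
the volume of $M$ to $(4\pi)^d\prod_i\sin^2x_i\,dx$. Hence
\[
Ju=(4\pi)^{-d/2}\Bigl(\frac{u}{\prod_i\sin x_i}\Bigr)\circ X
\]
is an isometry from $L^2(Q)$ onto a closed subspace $\mathcal H$ of $L^2(M)$, and it
preserves positivity.

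On $\mathbb S^3$, the function $\sin(mx)/\sin x$ is a zonal harmonic with eigenvalue
$m^2-1$. So $\mathcal H$ is spanned by eigenfunctions, with eigenvalues
$\tilde\lambda_j$. Expanding in these, we see that $J$ maps $H^1_0(Q)$ into $H^1(M)$,
with $\|\nabla Ju\|^2=\|\nabla u\|^2-d\|u\|^2$.

Let $u$ be a Dirichlet eigenfunction with eigenvalue $d+\tilde\lambda>d$. The
normalized functions $J(|u|\mathbf 1_D)$, where $D$ runs over the nodal domains,
satisfy the assumptions of Proposition~\ref{prop:trace} with $\tilde\lambda$ in place
of $\lambda$. By Proposition~\ref{prop:Yang}, applied to $Q$, the sequence
$(\tilde\lambda_j)$ satisfies~\eqref{eq:Yang} with $b=d$. This is $b=AdK/4$ with
$A=K=2$. Thus~\eqref{eq:combined} holds for the shifted eigenvalues, and Case~2 of
Subsection~\ref{sec:power} is unchanged.

In Case~1 we must use~\eqref{eq:pair1} in dimension $3d$. We take $r=1/13$, which
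gives $\tau=13d/(112\tilde\lambda)\leq d/(8\tilde\lambda)$ and $G\geq d/4394$. We
conclude that
\[
\mu(u)\leq\max\bigl\{(3n)^{2048/2049},\ 3e^{-d/4394}\,n\bigr\}.
\]
The eigenvalue $\lambda_2=d+3$ has multiplicity $d$, so all later eigenvalues have
$n\geq d+2$. Theorem~\ref{thm:sharp}(b) follows as in the previous subsection.

\section{On Pleijel's theorem}\label{sec:Pleijel}
Let $C_d=(2\pi)^{-d}\omega_d$ be the Weyl constant, where $\omega_d$ is the volume
of the unit ball. The Pleijel constant is $\gamma(d)=C_d^{-1}\Lambda_d^{-d/2}$, where
$\Lambda_d$ is the Dirichlet ground state energy of the ball of volume one. The
Faber--Krahn inequality says that a non-zero $\psi\in H^1(\mathbb R^d)$ with
$\|\nabla\psi\|^2\leq\Lambda\|\psi\|^2$ satisfies
\begin{equation}\label{eq:FK}
|\{\psi\neq0\}|\geq\bigl(\gamma(d)\,C_d\,\Lambda^{d/2}\bigr)^{-1}.
\end{equation}

In this section $\Omega$, $\sigma$, $\lambda$ and $\eta$ are as in
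Theorem~\ref{thm:convex}, so that $\eta\leq1/2$. We put
\[
T=\frac d{4\eta\lambda}\,,\qquad\delta=\frac{2d}{\eta\sqrt\lambda}\,,\qquad
\Omega'=\{x:\dist(x,\Omega)<2\delta\}.
\]
By the Brunn--Minkowski inequality, the volume of the $s$-neighborhood of $\Omega$,
raised to the power $1/d$, is concave in $s$. Comparing with the tangent at $s=0$,
we get
\begin{equation}\label{eq:volume}
|\Omega'|\leq|\Omega|\Bigl(1+\frac{2\delta\sigma}d\Bigr)^d\leq|\Omega|\,e^{4d\eta}.
\end{equation}

Let $g_s=e^{s\Delta}\mathbf 1_\Omega$, for the heat flow in all of $\mathbb R^d$.
This function is smooth and positive, and it is log-concave by Pr\'ekopa's
theorem~\cite{Pr}. Consider the probability measure on $\Omega$ with density
proportional to $y\mapsto e^{-|x-y|^2/(4s)}$, and let $m(x)\in\overline\Omega$ be its
barycenter. Then $\nabla\log g_s=(m(x)-x)/(2s)$, and $\Hess\log g_s+1/(2s)$ is a
positive multiple of its covariance matrix. Hence
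\begin{equation}\label{eq:g}
|\nabla\log g_s|\geq\frac{\dist(x,\Omega)}{2s}\,,\qquad
-\frac1{2s}\leq\Hess\log g_s\leq0.
\end{equation}
The next lemma uses the construction of Kim and Milman~\cite{KM}.

\begin{lemma}\label{lem:contraction}
There is a $1$-Lipschitz map $S\colon\mathbb R^d\to\overline\Omega$ which sends the
measure $g_T\,dx$ to the Lebesgue measure on $\Omega$.
\end{lemma}

\begin{proof}
Fix $0<s_0<T$. By~\eqref{eq:g}, the vector field $-\nabla\log g_s$ is Lipschitz,
uniformly for $s_0\leq s\leq T$, and it is monotone. Its flow from time $s_0$ to
time $T$ is therefore a diffeomorphism which does not decrease distances. It sends
$g_{s_0}\,dx$ to $g_T\,dx$, because the heat equation is the continuity equation for
this field. Its inverse $S_{s_0}$ is $1$-Lipschitz and sends $g_T\,dx$ to
$g_{s_0}\,dx$.

As $s_0\to0$, the latter measures converge to $\mathbf 1_\Omega\,dx$. This forces
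$S_{s_0}(0)$ to stay bounded. A locally uniform limit along a subsequence is the
required map.
\end{proof}

\begin{lemma}\label{lem:transfer}
There is a linear map $L\colon H^1(\Omega)\to H^1_0(\Omega')$ with the following
properties.
\begin{enumerate}
\item[(i)] If $f_1f_2=0$ almost everywhere, then $Lf_1\,Lf_2=0$ almost everywhere.
\item[(ii)] If $f\neq0$ and $\|\nabla f\|^2\leq z\|f\|^2$, with $0\leq z\leq\lambda$,
then $Lf\neq0$ and $\|\nabla Lf\|^2\leq(z+2\eta\lambda)\|Lf\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g=g_T$ and $\psi=\sqrt g\,(f\circ S)$, so that $\|\psi\|=\|f\|$. Let
\[
\alpha(x)=\frac\pi2\min\Bigl\{1,\Bigl(\frac{\dist(x,\Omega)}\delta-1\Bigr)_+\Bigr\},
\]
and define $Lf=\psi\cos\alpha$ and $\tilde Lf=\psi\sin\alpha$. Property~(i) is clear.

Assume first that $f$ is the restriction of a smooth function on $\mathbb R^d$. By
Lemma~\ref{lem:contraction} and an integration by parts, which is justified by the
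Gaussian decay of $g$,
\[
\int_\Omega|\nabla f|^2\geq\int_{\mathbb R^d}g\,|\nabla(f\circ S)|^2
=\int_{\mathbb R^d}\bigl(|\nabla\psi|^2+V\psi^2\bigr),
\]
where $V=\frac14|\nabla\log g|^2+\frac12\Delta\log g$. By~\eqref{eq:g} and the choice
of $T$ and $\delta$,
\[
V\geq\frac{\dist(x,\Omega)^2}{16T^2}-\frac d{4T}\geq4\lambda\sin^2\alpha-\eta\lambda.
\]
We also have
\[
|\nabla Lf|^2+|\nabla\tilde Lf|^2=|\nabla\psi|^2+|\nabla\alpha|^2\psi^2,\qquad
|\nabla\alpha|^2\leq\frac{\pi^2}{4\delta^2}\leq\eta\lambda.
\]
It follows that
\[
\|\nabla Lf\|^2+4\lambda\|\tilde Lf\|^2\leq\|\nabla f\|^2+2\eta\lambda\|f\|^2.
\]
Here $Lf$ is Lipschitz and vanishes outside $\Omega'$. By density, $L$ maps all of
$H^1(\Omega)$ into $H^1_0(\Omega')$, and the inequality remains true.

Since $\|f\|^2=\|Lf\|^2+\|\tilde Lf\|^2$, a function as in~(ii) satisfies
\[
\|\nabla Lf\|^2+(4\lambda-z-2\eta\lambda)\|\tilde Lf\|^2\leq(z+2\eta\lambda)\|Lf\|^2.
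\]
The coefficient of $\|\tilde Lf\|^2$ is positive, and~(ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Put $W=C_d|\Omega|\lambda^{d/2}$. We compare both $\mu(u)$ and $N(\lambda)$ with $W$.

\emph{The number of nodal domains.} For each nodal domain $D$, the function
$u\mathbf 1_D$ belongs to $H^1(\Omega)$ and has Rayleigh quotient $\lambda$. By
Lemma~\ref{lem:transfer}, the functions $L(u\mathbf 1_D)$ are non-zero, live on
disjoint subsets of $\Omega'$, and have Rayleigh quotients at most
$(1+2\eta)\lambda$. From~\eqref{eq:FK} and~\eqref{eq:volume} we get
\begin{equation}\label{eq:mu}
\mu(u)\leq\gamma(d)\,e^{4d\eta}(1+2\eta)^{d/2}\,W\leq\gamma(d)\,e^{5d\eta}\,W.
\end{equation}

\emph{The number of eigenvalues.} Let $R(z)=\sum_j(z-\lambda_j)_+$ and $a=1+d/2$.
We use two classical inequalities, see~\cite{La}. Kr\"oger's inequality~\cite{Kr}
for the Neumann eigenvalues is $R(\lambda)\geq\lambda W/a$. Berezin's
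inequality~\cite{Ber} for the Dirichlet eigenvalues $\lambda_j'$ of $\Omega'$ is
\[
\sum_j(z-\lambda_j')_+\leq C_d|\Omega'|\,z_+^a/a.
\]
Applying Lemma~\ref{lem:transfer}(ii) to the span of the first $j$ Neumann
eigenfunctions, we obtain $\lambda_j'\leq\lambda_j+2\eta\lambda$ whenever
$\lambda_j\leq\lambda$.

Now put $y=\sqrt{a\eta}$, $x=8\eta+y/a$ and $z=(1-x-2\eta)\lambda$. By Berezin's
inequality and~\eqref{eq:volume},
\[
R(z)\leq e^{4d\eta}(1-x)_+^a\,\frac{\lambda W}a\leq e^{-y}\,\frac{\lambda W}a\,.
\]
Since $R(\lambda)-R(z)\leq(\lambda-z)N(\lambda)$ and $1-e^{-y}\geq y/(1+y)$, we find
\begin{equation}\label{eq:N}
N(\lambda)\geq\frac{1-e^{-y}}{y+10y^2}\,W\geq\frac{W}{(1+y)(1+10y)}\geq e^{-11y}\,W.
\end{equation}
As $a\leq d$, the inequality of the theorem follows from~\eqref{eq:mu}
and~\eqref{eq:N}.

Finally, $\gamma(d)<1$ for all $d\geq2$ by~\cite{BeMe}, and
$\gamma(d)^{1/d}\to2/e$ by~\cite{HPS}. Hence $q=\sup_{d\geq2}\gamma(d)^{1/d}<1$. We
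have proved that
\[
\frac{\mu(u)}n\leq\bigl(q\,e^{5\eta+8\sqrt\eta}\bigr)^d,
\]
and the right-hand side is less than $1$ once $\eta$ is below a universal constant.
\end{proof}

\begin{remark}
The scale $\sigma^2$ cannot be lowered. In the rectangle $(0,1)\times(0,w)$, all
Neumann eigenvalues below $\pi^2/w^2$ are Courant sharp, and $\sigma\sim2/w$ as
$w\to0$.
\end{remark}

\end{document}
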